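# Entropy and dimension of Furstenberg measures without Diophantine assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Furstenberg measure of every finitely supported, Zariski dense random walk on $\mathrm{SL}_2(\mathbb R)$ has dimension $\min\{1,h/2\lambda_1\}$, where $h$ is the random walk entropy and $\lambda_1$ the Lyapunov exponent. Hochman and Solomyak proved this under a Diophantine condition. We deduce it from a formula for the Furstenberg entropy of the flag variety, valid in every simple real Lie group with no separation assumption. The formula determines when the stationary measure has full dimension, and when the flag variety is the Poisson boundary.

## 1. Introduction

Let $G$ be a connected, non-compact, simple real Lie group with finite centre. Let $F=G/P$ be its full flag variety and put $D=\dim F$. Throughout, $\mu$ is a finitely supported probability measure on $G$ whose support generates a Zariski dense subgroup (over $\mathbb R$).

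Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $S_n=g_1\cdots g_n$. The *Furstenberg measure* $\nu$ is the unique $\mu$-stationary probability measure on $F$. Define

$$h=\lim_n\frac{H(S_n)}n,\qquad h_F=\sum_g\mu(g)\,\mathrm{KL}(g\nu\,\|\,\nu),\qquad \chi=-\sum_g\mu(g)\int\log J_g\,d\nu ,$$

where $J_g$ is the Jacobian of $g$ on $F$. These are the random walk entropy, the Furstenberg entropy and the rate of volume contraction.

By Furstenberg's formula, $\chi$ is the sum of the positive roots, with multiplicity, evaluated on the Lyapunov vector $\lambda$. For $\mathrm{SL}_k(\mathbb R)$ this gives $\chi=\sum_{i<j}(\lambda_i-\lambda_j)$. For isometries of real hyperbolic space $\mathbb H^{D+1}$ it gives $\chi=D\ell$, where $\ell$ is the drift.

### Results

**Theorem A.** *For every such $G$ and $\mu$,*
$$h_F=\min\{h,\chi\}.$$
*Moreover, $\dim\nu=\dim F$ if and only if $h\ge\chi$, and $(F,\nu)$ is the Poisson boundary of $\mu$ if and only if $h\le\chi$.*

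Here the Poisson boundary is that of the countable group generated by $\operatorname{supp}\mu$.

**Theorem B.** *If $G=\mathrm{Isom}^+(\mathbb H^{D+1})$, then $\dim\nu=\min\{D,h/\ell\}$. In particular,*
$$\dim\nu=\min\Big\{1,\frac h{2\lambda_1}\Big\}\ \text{ for }\mathrm{SL}_2(\mathbb R),\qquad \dim\nu=\min\Big\{2,\frac h{2\lambda_1}\Big\}\ \text{ for }\mathrm{SL}_2(\mathbb C).$$

In $\mathrm{SL}_2(\mathbb R)$, Zariski density means that the group is unbounded and preserves no finite subset of $\mathbb{RP}^1$.

**Corollary C.** *For every $\delta>0$ there is a neighbourhood $U$ of the identity in $\mathrm{SL}_2(\mathbb R)$ such that $\dim\nu=1$ whenever $\mu$ is Zariski dense, is supported in $U$, and has all its atoms of mass at least $\delta$.*

**Corollary D (exact overlaps for Möbius systems).** *Let $f_1,\dots,f_k\in \mathrm{PSL}_2(\mathbb R)$ map a compact interval of $\mathbb R$ into itself, with $0<f_i'<1$ there. Suppose they have no common fixed point in $\mathbb{RP}^1$ and freely generate a semigroup. Then their attractor has Hausdorff dimension $\min\{1,s\}$, where $s$ is the zero of $\lim_n\frac1n\log\sum_{|w|=n}\|f_w'\|_\infty^s$.*

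### Previous results

- Hochman and Solomyak [HS] proved the $\mathrm{SL}_2(\mathbb R)$ formula and Corollary C for *Diophantine* $\mu$. This means that distinct products of length $n$ are $c^n$-separated, which holds for algebraic entries. They asked whether the assumption is needed (see the discussion after their Theorem 1.3).
- Rapaport and Ren [RR2] proved the $\mathrm{SL}_2(\mathbb C)$ formula under a weak Diophantine condition. Solomyak and Takahashi [ST] proved Corollary D under exponential separation.
- The bounds $h_F\le h$ and $h_F\le\chi$ are known, and $h_F=h$ holds for discrete groups; see [KV, Le, LL]. Li, Pan and Xu [LPX] computed the dimension on $\mathbb{RP}^2$ in terms of Furstenberg entropy, assuming exponential separation. Absolutely continuous examples are given in [Bo, BQ3, Ki].
- The exact overlaps conjecture for self-similar measures on $\mathbb R$ was recently proved by OpenAI [OA] and by Kittle and Kogler [KK]. Rapaport [Ra2] treated diagonal self-affine systems. As [KK] point out, their method relies on addition being commutative. We do not use these results.

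Theorem B and the corollaries remove all separation assumptions. In higher rank, to my knowledge, Theorem A is new even for matrices with algebraic entries.

### Method

We adapt the entropy increase scheme of Rapaport and Ren [RR1], which builds on Varjú [Va] and Breuillard–Varjú [BV]. It has three steps.

1. Entropy hidden at very fine scales in different blocks of the walk is moved to a common range of scales.
2. Entropy in that range yields a definite mass of two-point, or *Bernoulli*, measures [RR1, Proposition 3.1].
3. A Bernoulli measure produces an entropy gain unless the other measure is saturated. This is shown by iterating the two-point displacement, using average entropy to avoid error terms [RR1, Proposition 3.5].

In [RR1], entropy of density $\beta$ yields a gain of only $\beta/\log\beta^{-1}$. Arithmetic input is therefore needed to limit how thinly the hidden entropy is spread.

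The new point here is that, in a simple group, perturbations of different blocks almost never cancel (Lemma 2.3). We can therefore collect a fixed proportion of the hidden entropy, however thinly it is spread, before passing to Bernoulli measures (Proposition 4.3).

Lemma 3.2 is a form of Hochman's telescoping argument [Ho]. The argument of §4.2 is in the spirit of the exponential drift of [BQ2]. Smoothing a stopped walk inside the group also appears in [Ki].

## 2. Preliminaries

Dividing by the centre changes $H(S_n)$ by a bounded amount. We may therefore assume that $G\subset\mathrm{GL}(\mathfrak g)$ is adjoint, and we write $gX$ for $\mathrm{Ad}(g)X$. Logarithms are natural. The constants $C,c>0$ may change from line to line, and depend only on $G$ and $\mu$ unless we say otherwise.

A Cartan involution gives a maximal compact subgroup $K$ and an inner product on $\mathfrak g$. The operator norm satisfies $\|g\|=\|g^{-1}\|\ge1$. Let $d$ be the associated left-invariant Riemannian distance on $G$, and put $|u|=d(1,u)$. Then
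$$|uv|\le|u|+|v|,\qquad |u^{-1}|=|u|,\qquad |g^{-1}ug|\le\|g\|\,|u|.\tag{2.1}$$
We also write $d$ for a $K$-invariant Riemannian distance on $F$, and for the distance on the symmetric space $G/K$, whose base point is $o$.

Fix $r_0>0$ such that each $u$ with $|u|\le r_0$ equals $\exp X$, where $X=\log u$ satisfies $\|X\|/2\le|u|\le\|X\|$ and $\|\mathrm{ad}X\|<\pi$. By uniqueness of the principal matrix logarithm,
$$|u|,\ |g^{-1}ug|\le r_0\quad\Longrightarrow\quad \log(g^{-1}ug)=g^{-1}\log u.\tag{2.2}$$
Fix an integer $A\ge1$ such that $\|g\|\le e^A$ and $\mu(g)\ge e^{-A}$ for all $g\in\operatorname{supp}\mu$.

For integers $t\ge0$, let $\mathcal Q_t$ and $\mathcal D_t$ be Voronoi partitions of $G$ and $F$ given by maximal $e^{-t}/2$-separated sets. Each cell has diameter at most $e^{-t}$ and contains an open ball of radius $e^{-t}/4$. A ball of radius $O(e^{-t})$ meets $O(1)$ cells of level $t$, and at most $Ce^{Cs}$ cells of level $t+s$.

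We use four standard facts. They also hold for the law $\check\mu$ of $g_1^{-1}$. For (F1), (F3) and the regularity of $\lambda$, see [BQ1, Chapters 10, 13 and 14].

**(F1) Contraction.** There is $\gamma>0$ such that $\mathbb E\,d(S_nx,S_ny)\le Ce^{-2\gamma n}$ for all $x,y\in F$. Hence $S_nx$ converges to a random point $\xi$ with law $\nu$, which does not depend on $x$. Given $S_n$, the point $\xi$ has law $S_n\nu$.

**(F2) Ray approximation** [Ka]. The vector $\lambda$ lies in the open Weyl chamber. If $k_\xi\in K$ represents $\xi$, then $\mathbb E\,d(S_no,\,k_\xi\exp(n\lambda)o)=o(n)$.

**(F3) Large deviations.** Let $s_1\ge s_2\ge\cdots$ be the singular values on $\mathfrak g$, and let $\kappa_1\ge\kappa_2\ge\cdots$ be the corresponding Lyapunov exponents. For each $\varepsilon>0$ and each unit vector $X$, outside an event of probability $C_\varepsilon e^{-c_\varepsilon n}$,
$$|\log s_j(S_n)-n\kappa_j|\le\varepsilon n\ \text{ for all }j,\qquad \big|\log\|S_nX\|-n\kappa_1\big|\le\varepsilon n.$$
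The constants do not depend on $X$. If $p$ is the multiplicity of the highest restricted root, then $s_1(g)=\dots=s_p(g)$ for every $g$. Regularity of $\lambda$ gives $\kappa_1>0$ and $\kappa_1>\kappa_{p+1}$.

**(F4) Exact dimension.** The measure $\nu$ is exact dimensional, so $H(\nu,\mathcal D_t)/t\to\dim\nu$. Indeed, [Ra1] proves exact dimensionality for finitely supported, strongly irreducible, proximal walks on projective space, and $F$ embeds equivariantly in such a space.

**Lemma 2.1.** *For every unit vector $X\in\mathfrak g$ and every $t\ge0$,*
$$\mathbb P\big(\exists j:\ \|S_j^{-1}X\|<e^{-t}\|S_j\|\big)\le Ce^{-ct}.$$

*Proof.* Put $L_j=S_j^{-1}$, $\eta=(\kappa_1-\kappa_{p+1})/4$ and $i=\lfloor t/(2A+2\eta)\rfloor$. We may assume that $i$ is large. By (F3), outside probability $Ce^{-ci}$,
$$\|L_iX\|\ge e^{-\eta i}\|L_i\|,\qquad s_{p+1}(L_j)\le e^{-2\eta j}\|L_j\|\ \text{ for all }j\ge i.$$
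Let $\Pi_j$ be the orthogonal projection onto the span of the top $p$ right singular vectors of $L_j$. For $j\ge i$,
$$\|\Pi_{j+1}-\Pi_j\|=\|\Pi_{j+1}(1-\Pi_j)\|\le\frac{\|L_{j+1}(1-\Pi_j)\|}{\|L_{j+1}\|}\le e^{2A-2\eta j}.$$
Also $\|\Pi_iX\|\ge e^{-\eta i}-e^{-2\eta i}$. Hence $\|L_jX\|/\|L_j\|\ge\|\Pi_jX\|\ge e^{-\eta i}/2$ for all $j\ge i$. For $j<i$ this ratio is at least $e^{-2Ai}$. Both bounds are at least $e^{-t}$. ∎

**Lemma 2.2.** *Let $g\in G$, $0<|u|\le r_0$ and $t\ge0$. Each of the following events has probability at most $Ce^{-ct}$:*

*(a) $\|gS_j\|<e^{-t}\|g\|\,\|S_j\|$ for some $j$;*

*(b) $|S_j^{-1}uS_j|<\min\{r_0,\ e^{-t}\|S_j\|\,|u|\}$ for some $j$.*

*Proof.* For (a), choose a unit vector $X_0$ with $\|g^{-1}X_0\|=\|g\|$. Then $\|gS_j\|\ge\|S_j^{-1}g^{-1}X_0\|$, and Lemma 2.1 applies. For (b), apply Lemma 2.1 to the direction of $\log u$ and use (2.2). ∎

The next lemma says that an earlier error $E$ is unlikely to cancel a new one when a random word separates them.

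**Lemma 2.3 (no cancellation).** *Let $B',B''\in\operatorname{supp}\mu^{*n}$ satisfy $0<d(B',B'')\le e^{-2An}$, and let $|E|\le r_0$. If $w$ has law $\mu^{*n}$, then*
$$\mathbb P\big(d(wB',EwB'')<e^{-4An}d(B',B'')\big)\le Ce^{-cn}.$$

*Proof.* By (2.2) and (F3), for each fixed $u$ with $0<|u|\le r_0$ and either choice of sign,
$$\mathbb P\big(|w^{\pm1}uw^{\mp1}|\le\min\{r_0,2|u|\}\big)\le Ce^{-cn}.\tag{2.3}$$
Put $U=B'B''^{-1}$. By (2.1), $e^{-An}d(B',B'')\le|U|\le e^{-An}$. We may assume that $n$ is large, so that $2|U|\le r_0$. Put
$$z=w^{-1}EwU^{-1}=B'\,(B'^{-1}w^{-1}EwB'')\,B'^{-1}.$$
On the event in the statement, $|z|\le e^{-2An}|U|$, and hence $|wzw^{-1}|\le|U|$.

If $|E|\le|U|$, the identity $wUw^{-1}=(wzw^{-1})^{-1}E$ gives $|wUw^{-1}|\le2|U|$. If $|E|>|U|$, the identity $w^{-1}Ew=zU$ gives $|w^{-1}Ew|\le2|U|\le\min\{r_0,2|E|\}$. In either case (2.3) applies. ∎

## 3. Average entropy on the group

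Let $v_0,v_1,\dots$ be independent of each other and of the walk, with $v_t$ uniform for Haar measure on $\{|v|\le e^{-t}\}$. Put
$$V_t=\lim_{T\to\infty}v_T\cdots v_{t+1}v_t,\qquad V=V_0.$$
Then $V_t=V_{t+1}v_t$ and $|V_t|\le2e^{-t}$, and $V_t$ has a bounded density. We have $uV_t=V_{t+1}u'v_t$ with $u'=V_{t+1}^{-1}uV_{t+1}$, so $|u'|\le C|u|$. Comparing two nearby balls gives
$$\|\mathrm{law}(uV_t)-\mathrm{law}(V_t)\|_{TV}\le Ce^t|u|.\tag{3.1}$$

Write $\mathrm{Ent}$ for differential entropy, with respect to Haar measure on $G$ or normalised volume on $F$. Write $I$ for mutual information. Our analogue of the average entropy of [RR1] is
$$a_N=\mathrm{Ent}(S_NV)-\mathrm{Ent}(V)=I(S_N;S_NV).$$

For large $C$, the integral $\int_G e^{-Cd(go,x)}dg$ is finite and independent of $x\in G/K$. Gibbs' inequality then gives, for any random variable $W$ and any measurable map $f$ into $G/K$,
$$\mathrm{Ent}(S_NV\mid W)\le C+C\,\mathbb E\,d(S_No,f(W)).\tag{3.2}$$

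**Lemma 3.1.** *We have $a_N/N\to h_F$. In particular, $h_F\le h$ and $H(\mu^{*N},\mathcal Q_0)\le Nh_F+o(N)$.*

*Proof.* By definition $I(g_1;\xi)=h_F$, and the chain rule gives $I(S_N;\xi)=Nh_F$.

Fix $x_0\in F$. By (F1), $S_{N+1}Vx_0\to\xi$ in probability. Lower semicontinuity of mutual information and data processing give
$$h_F\le\liminf_N I(g_1;S_{N+1}V)=\liminf_N(a_{N+1}-a_N).$$
Conversely, by (3.2) and (F2),
$$a_N\le I(\xi;S_NV)+I(S_N;S_NV\mid\xi)\le Nh_F+\mathrm{Ent}(S_NV\mid\xi)-\mathrm{Ent}(V)\le Nh_F+o(N).$$
Finally, $a_N\le H(S_N)$, and $S_NV$ determines $\mathcal Q_0(S_N)$ up to $O(1)$ choices. ∎

Once $S_N$ is known at unit scale, the near future carries little further information about it.

**Lemma 3.2.** *Let $V'$ be an independent copy of $V$. As $m\to\infty$,*
$$\liminf_{N\to\infty}I(S_N;\,S_{N+m}V'\mid S_NV)=o(m).$$

*Proof.* Put $Y=S_NV$ and $W=S_{N+m}V'$. Then
$$I(S_N;W\mid Y)=\mathrm{Ent}(W\mid Y)-\mathrm{Ent}(S_mV)=a_{N+m}-a_N-a_m+\mathrm{Ent}(Y\mid W)-\mathrm{Ent}(V).$$
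By Lemma 3.1, $\liminf_N(a_{N+m}-a_N)\le mh_F=a_m+o(m)$. It remains to show that $\mathrm{Ent}(Y\mid W)\le o(m)$ uniformly in $N$.

The elements $\check S_j=S_{N+m}^{-1}S_{N+m-j}$, for $0\le j\le N+m$, form the start of a $\check\mu$-walk. Extend it independently. By (F2) there is a constant-speed ray $r$ from $o$ such that $e_j:=\mathbb E\,d(\check S_jo,r(j))=o(j)$.

Let $x$ be the point at fraction $m/(N+m)$ along the geodesic from $o$ to $\check S_{N+m}o$. Convexity of the distance in $G/K$ gives
$$\mathbb E\,d(x,\check S_mo)\le e_m+m\,\frac{e_{N+m}}{N+m}=o(m)$$
uniformly in $N$.

Now translate by $S_{N+m}$. The point $S_No$ lies within expected distance $o(m)$ of the point at fraction $m/(N+m)$ from $S_{N+m}o$ to $o$. By convexity again, replacing $S_{N+m}o$ by $Wo$ moves this point by $O(1)$. Apply (3.2). ∎

**Lemma 3.3.** *We have $h_F\le\chi$, with equality if and only if $\dim\nu=D$.*

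*Proof.* Let $x$ be uniform on $F$ and independent of the walk, and let $\eta_N$ be the law of $S_Nx$. By change of variables,
$$I(g_1;S_{N+1}x)=\mathrm{Ent}(\eta_{N+1})-\mathrm{Ent}(\eta_N)-\sum_g\mu(g)\int\log J_g\,d\eta_N.$$
Since $\eta_N\to\nu$, lower semicontinuity gives $h_F\le\chi+\liminf_N\mathrm{Ent}(\eta_N)/N$. As $\mathrm{Ent}(\eta_N)\le0$, we obtain $h_F\le\chi$.

Suppose that $h_F=\chi$. Then $\mathrm{Ent}(\eta_N)=o(N)$. Take $N=\lceil t/\gamma\rceil$. By (F1), $\mathbb P(d(S_Nx,\xi)>e^{-t})\le Ce^{-t}$. Hence
$$H(\nu,\mathcal D_t)\ge H(\eta_N,\mathcal D_t)-C\ge Dt+\mathrm{Ent}(\eta_N)-C=Dt-o(t),$$
so $\dim\nu=D$.

Conversely, suppose that $\dim\nu=D$. Choose an integer $C_0$ such that $\log J_{g^{-1}}$ is $e^{C_0m}$-Lipschitz for all $m$ and all $g\in\operatorname{supp}\mu^{*m}$. Put $t=C_0m$. If $gx\in Q\in\mathcal D_t$, then $\mathrm{vol}(g^{-1}Q)\ge ce^{-Dt}/J_g(x)$. Gibbs' inequality with the probability vector $(\mathrm{vol}(g^{-1}Q))_Q$ gives
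$$H(g\nu,\mathcal D_t)\le Dt+\int\log J_g\,d\nu+C.$$
Averaging over $g$ and using stationarity,
$$H(\nu,\mathcal D_t)\le I(S_m;\xi)+\mathbb E\,H(S_m\nu,\mathcal D_t)\le mh_F+Dt-m\chi+C.$$
The left side is $Dt-o(m)$, so $h_F\ge\chi$. ∎

## 4. An entropy gap gives Bernoulli pairs at every scale

Let $\theta$ be a finitely supported finite measure on $G$, and let $t\ge0$ and $b\ge1$ be integers. Define $\beta_{t,b}(\theta)$ as the largest mass of a measure $\pi$ on $G\times G$ such that

- both marginals of $\pi$ are at most $\theta$, and
- $\pi$ is supported on pairs with $e^{-t-b}\le d(g,g')\le e^{-t+b}$.

The functional $\beta_{t,b}$ is monotone, positively homogeneous, superadditive and invariant under left translation. It is also nondecreasing in $b$. Since $\mu^{*(N+1)}=\sum_g\mu(g)\,g\mu^{*N}$, the sequence $\beta_{t,b}(\mu^{*N})$ is nondecreasing in $N$. Denote its limit by $\beta^*_{t,b}\in[0,1]$.

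**Theorem 4.1.** *If $h>h_F$, then $\inf_{t\ge0}\beta^*_{t,b}>0$ for some $b$.*

We start with a simple counterpart of [RR1, Proposition 3.1].

**Lemma 4.2.** *For each $\varepsilon>0$ there are $b\ge1$ and $c_\varepsilon>0$ with the following property. Suppose that $\theta$ is a finitely supported probability measure, that $t_1-t_0$ is large in terms of $\varepsilon$, and that*
$$H(\theta,\mathcal Q_{t_1})-H(\theta,\mathcal Q_{t_0})\ge\varepsilon(t_1-t_0).$$
*Then $\sum_{t_0\le t<t_1}\beta_{t,b}(\theta)\ge c_\varepsilon(t_1-t_0)$.*

*Proof.* For $Q\in\mathcal Q_t$, let $\theta_Q$ be the conditional measure and put $p_Q=(\theta_Q\times\theta_Q)\{d\ge e^{-t-b}\}$. Then $\sum_Q\theta(Q)p_Q\le\beta_{t,b}(\theta)$.

Some ball of radius $e^{-t-b}$ has $\theta_Q$-mass at least $1-p_Q$, so $H(\theta_Q,\mathcal Q_{t+b})\le C+Cb\,p_Q$. Therefore
$$H(\theta,\mathcal Q_{t+b})-H(\theta,\mathcal Q_t)\le C+Cb\,\beta_{t,b}(\theta).$$
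Choose $b\ge4C/\varepsilon$ and sum over $t=t_0,t_0+b,\dots$. The last incomplete step contributes $O(b)$. ∎

### 4.1 Collecting the hidden entropy

**Proposition 4.3.** *If $h>h_F$, then $\limsup_{t\to\infty}\beta^*_{t,b}>0$ for some $b$.*

*Proof.* Put $\delta=(h-h_F)/3$. Let $n$ be large and put $R=4An$. We will find $t\ge cn$ with $\beta^*_{t,b}\ge c$, where $b$ and $c$ do not depend on $n$. By Lemma 3.1,
$$H(\mu^{*n})-H(\mu^{*n},\mathcal Q_0)\ge2\delta n.$$

For $k\ge1$, join two points of $\operatorname{supp}\mu^{*n}$ when their distance is at most $e^{-(k+4)R}$. Let $\mathcal P_k$ be the partition into connected components. The support has at most $e^{An}$ points, so:

- the atoms of $\mathcal P_k$ have diameter at most $e^{An-(k+4)R}$;
- distinct atoms of $\mathcal P_k$ are more than $e^{-(k+4)R}$ apart;
- $\mathcal P_{k+1}$ refines $\mathcal P_k$, and $\mathcal P_{L+1}$ is the partition into points for some $L$.

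We have no bound on $L$, and no constant below depends on it. Put $\delta_k=H(\mu^{*n},\mathcal P_{k+1}\mid\mathcal P_k)$.

Suppose first that $\sum_k\delta_k<\delta n$. Since $\mathcal Q_{5R}$ refines $\mathcal P_1$ on the support, we get $H(\mu^{*n},\mathcal Q_{5R})-H(\mu^{*n},\mathcal Q_0)\ge\delta n$. Lemma 4.2 gives $\sum_{t<5R}\beta^*_{t,b}\ge cn$. Each term is at most $1$, so the required $t$ exists, with a smaller $c$.

From now on we assume that
$$\delta n\le\sum_{k=1}^L\delta_k\le An.\tag{4.1}$$

**Step 1: three coupled walks.** For each $1\le k\le L$, independently, sample the following *level $k$ data*.

- For each atom $\alpha\in\mathcal P_{k+1}$, choose a representative $\rho_k(\alpha)\in\alpha$ with law $\mu^{*n}(\cdot\mid\alpha)$.
- Independently, choose an atom $P_k\in\mathcal P_k$ according to $\mu^{*n}$.
- Given these choices, choose three independent atoms $\alpha_k,\alpha_k',\alpha_k''\in\mathcal P_{k+1}$ according to $\mu^{*n}(\cdot\mid P_k)$.

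Each of $\rho_k(\alpha_k)$, $\rho_k(\alpha_k')$ and $\rho_k(\alpha_k'')$ has law $\mu^{*n}$. Call level $k$ *split* if its three atoms are not all equal. Since $1-x\le-\log x$, this has probability at most $2\delta_k$. Thus
$$\sum_k\mathbb P(k\text{ is split})\le2An.\tag{4.2}$$

Also sample independent elements $w_j,\tilde B_j$ for $j\ge1$, all with law $\mu^{*n}$. Fix an integer $i\ge L$. No constant will depend on $i$. We define walks starting at the identity by
$$T_j=T_{j-1}w_jB_j,\qquad T_j'=T'_{j-1}w_jB_j',\qquad T_j''=T''_{j-1}w_jB_j''.$$
The blocks are chosen recursively. Let
$$\sigma_l=\min\{j:\|T_j\|\ge e^{lR}\},\qquad j_k=\sigma_{i-k}+1,\qquad\tau=\sigma_i.$$
If $j=j_k$ for some $1\le k\le L$, set $(B_j,B_j',B_j'')=(\rho_k(\alpha_k),\rho_k(\alpha'_k),\rho_k(\alpha''_k))$. Otherwise set all three blocks equal to $\tilde B_j$.

One step changes $\log\|T_j\|$ by at most $R/2$. Hence the $\sigma_l$ are strictly increasing, $j_L<\dots<j_1\le\tau$, and
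$$e^{(i-k-1/2)R}\le\|T_{j_k}\|\le e^{(i-k+1)R},\qquad \|T_\tau\|\ge e^{iR},\qquad\max_{j\le\tau}\|T_j\|\le e^{(i+1/2)R}.\tag{4.3}$$

Let $\mathcal F_j$ be generated by all the data used in the first $j$ steps. The data to be used at step $j+1$ are selected in an $\mathcal F_j$-measurable way and have not been used before. So each of $T,T',T''$ is a $\mu^{*2n}$-walk with respect to $(\mathcal F_j)$. In particular the stopping times are almost surely finite, and the strong Markov property applies.

**Step 2: the walks stay close.** Write $T_{l,j}=T_l^{-1}T_j$, and similarly for $T'$ and $T''$. We claim that, outside probability $Cne^{-cn}$,
$$d(T_{l,j},T'_{l,j}),\ d(T_{l,j},T''_{l,j})\le e^{-2R}\qquad\text{for all }0\le l\le j\le\tau.\tag{4.4}$$

Whether $k$ is split is known at time $j_k$. Apply Lemma 2.2(a) at that time, with $g=T_{j_k}$ and $t=n$, and sum the failure probabilities using (4.2). Outside probability $Cne^{-cn}$, every split level $k$ then satisfies
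$$\|T_{j_k,j}\|\le e^n\|T_j\|/\|T_{j_k}\|\le e^{n+(k+1)R}\qquad(j_k\le j\le\tau).$$
By (4.2) and Markov's inequality, we may also assume that at most $e^n$ levels are split.

With $U_r=B_r^{-1}B_r'$, we have the identity
$$T_{l,j}^{-1}T'_{l,j}=\prod_{r=l+1}^{j}T_{r,j}^{-1}\,U_r\,T_{r,j}.$$
A factor is nontrivial only if $r=j_k$ for a split level $k$. By (2.1), its size is then at most
$$e^{n+(k+1)R}\,e^{An-(k+4)R}=e^{n+An-3R}.$$
The sum of these sizes is at most $e^{2n+An-3R}\le e^{-2R}$. The same argument applies to $T''$. This proves (4.4).

**Step 3: different choices stay apart.** Write $\alpha'=(\alpha_k')_k$ and $\alpha''=(\alpha''_k)_k$. We claim that, outside probability $Cne^{-cn}$,
$$\alpha'\ne\alpha''\quad\Longrightarrow\quad d(T'_\tau,T''_\tau)>e^{-8R}.\tag{4.5}$$
Put $E_j=T_j'^{-1}T_j''$. For each $k$ with $\alpha_k'\ne\alpha_k''$, consider the following two statements.

(i) If $|E_{j_k-1}|\le r_0$, then $|E_{j_k}|\ge e^{-(k+6)R}$.

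(ii) If $0<|E_{j_k}|\le r_0$, then every $W=T'_{j_k,j}$ with $j\ge j_k$ satisfies
$$|W^{-1}E_{j_k}W|\ge\min\{r_0,\ e^{-n}\|W\|\,|E_{j_k}|\}.$$

Condition on $\mathcal F_{j_k-1}$ and on the level $k$ data. The word $w_{j_k}$ still has law $\mu^{*n}$, and $d(B'_{j_k},B''_{j_k})>e^{-(k+5)R}$. So (i) fails with conditional probability at most $Ce^{-cn}$, by Lemma 2.3. Given $\mathcal F_{j_k}$, statement (ii) fails with probability at most $Ce^{-cn}$, by Lemma 2.2(b).

By (4.2), outside probability $Cne^{-cn}$, both statements hold for all such $k$ and (4.4) also holds. On this event $|E_j|\le2e^{-2R}\le r_0$ for all $j\le\tau$.

Let $k$ be the least level with $\alpha'_k\ne\alpha''_k$. The walks $T'$ and $T''$ have the same increments after time $j_k$. Thus $E_\tau=W^{-1}E_{j_k}W$ with $W=T'_{j_k,\tau}$. By (4.4) and (4.3),
$$\|W\|\ge\tfrac12\|T_{j_k,\tau}\|\ge\tfrac12e^{(k-1)R}.$$
Now (i) and (ii) give $|E_\tau|\ge\frac12e^{-n-7R}>e^{-8R}$. This proves (4.5).

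Choose $c_1>0$ so that, for large $n$, (4.4) and (4.5) both hold outside probability $e^{-2c_1n}$.

**Step 4: entropy between the scales $2R$ and $8R$.** Let $\mathcal G$ be generated by all the sampled variables except $\alpha'$ and $\alpha''$. The walk $T$ and its stopping times are $\mathcal G$-measurable. Given $\mathcal G$, the vectors $\alpha'$ and $\alpha''$ are independent, with common law
$$q=\bigotimes_k\mu^{*n}(\cdot\mid P_k).$$
There is a $\mathcal G$-measurable map $\Phi$ with $T'_\tau=\Phi(\alpha')$ and $T''_\tau=\Phi(\alpha'')$.

The variable $Z=-\log q(\alpha')$ is a sum of independent variables with values in $[0,An]$ and means $\delta_k$. By (4.1),
$$\mathbb EZ^2\le(\mathbb EZ)^2+An\,\mathbb EZ\le2An\,\mathbb EZ.$$
The Paley–Zygmund inequality gives $\mathbb P(Z\ge\delta n/2)\ge\delta/(8A)=:4\varepsilon_0$.

Let $\Omega$ be the $\mathcal G$-measurable set of vectors $\omega\in\operatorname{supp}q$ that satisfy the three conditions
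$$q(\omega)\le e^{-\delta n/2},\qquad d(T_\tau,\Phi(\omega))\le e^{-2R},$$
$$q\{\tilde\omega\ne\omega:\ d(\Phi(\omega),\Phi(\tilde\omega))\le e^{-8R}\}\le e^{-c_1n}.$$
By Steps 2 and 3 and Markov's inequality, $\mathbb E\,q(\Omega)\ge3\varepsilon_0$ for large $n$. Hence $\mathbb P(q(\Omega)\ge\varepsilon_0)\ge2\varepsilon_0$.

Put $\theta_i=\Phi_*(q|_\Omega)$. This measure is supported in a ball of radius $e^{-2R}$. It gives mass at most $e^{-\delta n/2}+e^{-c_1n}$ to each cell of $\mathcal Q_{8R}$. When $q(\Omega)\ge\varepsilon_0$, its normalisation therefore has $\mathcal Q_{2R}$-entropy $O(1)$ and $\mathcal Q_{8R}$-entropy at least $cn$. By Lemma 4.2 there are $b$ and $c_2>0$, independent of $n$ and $i$, such that
$$\mathbb P\Big(\sum_{2R\le t<8R}\beta_{t,b}(\theta_i)\ge c_2n\Big)\ge2\varepsilon_0.\tag{4.6}$$

**Step 5: return to deterministic times.** Fix $j$. The measure $\mathbb E[\theta_i\mathbf 1_{\sigma_i=j}]$ is dominated by the law of $T_j'$, which is $\mu^{*2nj}$. By (4.3), it is supported on
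$$\{g:\ \tfrac12e^{iR}\le\|g\|\le2e^{(i+1/2)R}\}.$$
These sets are disjoint for different $i$, so the sum of the measures over $i\ge L$ is still dominated by $\mu^{*2nj}$. On the event $\{\sigma_i=j\}$, the measure $\theta_i$ takes finitely many values. Superadditivity therefore gives
$$\beta^*_{t,b}\ge\sum_{i\ge L}\mathbb E\big[\beta_{t,b}(\theta_i)\mathbf 1_{\sigma_i=j}\big].$$

Sum this over $1\le j\le J$ and $2R\le t<8R$. If $i\le\kappa_1J/(4A)$ and $J$ is large, then by (F3),
$$\mathbb P(\sigma_i>J)\le\mathbb P(\|S_{2nJ}\|<e^{\kappa_1nJ})\le\varepsilon_0.$$
Together with (4.6), this gives
$$J\sum_{2R\le t<8R}\beta^*_{t,b}\ge\Big(\frac{\kappa_1J}{4A}-L\Big)\varepsilon_0c_2n.$$
Divide by $J$ and let $J\to\infty$, which removes $L$. The sum has $24An$ terms, so $\beta^*_{t,b}\ge c$ for some $t\ge2R$. ∎

### 4.2 Proof of Theorem 4.1

By Proposition 4.3, there are $b$ and $\varepsilon>0$ such that $\beta^*_{t,b}>\varepsilon$ for arbitrarily large $t$. Given $t'\ge0$, choose such a $t\ge t'$ with $e^{-t+b}\le r_0$, and put $x=t-t'$. We will let pairs at scale $t$ drift apart to scale $t'$.

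Choose $N$ and a measure $\pi$ of mass $\varepsilon$ that is admissible for $\beta_{t,b}(\mu^{*N})$. Using the conditional law of a word given its product, lift $\pi$ to pairs of words of length $N$. Both marginals of the lift are at most $\mu^{\otimes N}$.

Let $\zeta$ be the first $j$ with $\|S_j\|\ge e^x$, so that $\|S_\zeta\|\le e^{x+A}$. By (2.1) and Lemma 2.2(b), there is $b'$, independent of $t$, $t'$ and $N$, such that every $(g,g')\in\operatorname{supp}\pi$ satisfies
$$e^{-t'-b'}\le d(gS_\zeta,g'S_\zeta)\le e^{-t'+b'}\tag{4.7}$$
with probability at least $3/4$. Choose $J$ with $\mathbb P(\zeta\le J)\ge3/4$.

For $0\le j\le J$, consider the pairs of words $(vgw,vg'w)$ of length $N+J$, weighted by
$$\mu^{\otimes(J-j)}(v)\,\pi(g,g')\,\mu^{\otimes j}(w).$$
Keep only those for which $\zeta(w)=j$ and (4.7) holds. Let $\pi'$ be the sum of the resulting measures over $j$. Its mass is at least $\varepsilon/2$.

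Each marginal of $\pi'$ has density at most $\mathcal N$ with respect to $\mu^{\otimes(N+J)}$, where
$$\mathcal N=\#\{j\le J:\ e^x\le\|W_j\|\le e^{x+A}\}$$
and $W_j$ is the product of the last $j$ letters.

We claim that $\mathbb E\mathcal N^2\le C$. Read the word backwards, and let $j_0$ be the first index counted. Choose a unit vector $X_0$ such that $X=W_{j_0}X_0$ has norm $\|W_{j_0}\|$. If $j_0+l$ is also counted, then the next $l$ letters expand $X$ by a factor of at most $e^A$. By (F3), this has conditional probability at most $Ce^{-cl}$. So $\mathcal N$ has a uniform exponential tail, and the claim follows.

Discard the pairs in which either word has $\mathcal N>M$. This removes mass at most $2\mathbb E[\mathcal N\mathbf 1_{\mathcal N>M}]\le2C/M$, which equals $\varepsilon/4$ for $M=8C/\varepsilon$. Divide what remains by $M$ and push it forward to $G\times G$. We obtain $\beta^*_{t',b'}\ge\varepsilon/(4M)$, a bound independent of $t'$. ∎

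## 5. Bernoulli pairs force full dimension

In this section we fix $b$ and $\varepsilon_1>0$ such that $\beta^*_{t,b}>\varepsilon_1$ for all $t$. Constants may now depend on $b$ and $\varepsilon_1$.

For a signed measure $\eta$ on $F$, put
$$\|\eta\|_t=\sup\Big\{\int\varphi\,d\eta:\ |\varphi|\le1,\ \mathrm{Lip}(\varphi)\le e^t\Big\}.$$
This norm is at most the total variation norm, and $\|g\eta\|_t\le\mathrm{Lip}(g)\|\eta\|_t$. For probability measures, Kantorovich duality gives
$$\|\eta-\eta'\|_t=\min\ \mathbb E\min\{2,e^td(z,z')\},\tag{5.1}$$
where the minimum is over couplings $(z,z')$ of $\eta$ and $\eta'$. Define
$$\Delta(t)=\inf\{\|u\nu-\nu\|_t:\ e^{-t-b}\le|u|\le e^{-t+b}\}.$$

If $\Delta(t)$ is not small, the Bernoulli pairs at scale $t$ produce a definite gain of information. Lemma 3.2 allows this at only a few scales.

**Proposition 5.1.** *We have $\frac1T\sum_{t\le T}\Delta(t)\to0$ as $T\to\infty$.*

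*Proof.* Fix an integer $s\ge1$ and let $m$ be large. By Lemma 3.2 and monotonicity in $N$, we can choose $N$ such that
$$I(S_N;S_{N+m}V'\mid S_NV)=o(m),\qquad\beta_{t,b}(\mu^{*N})\ge\varepsilon_1\ \text{ for all }t\le\gamma m.$$
Put $S=S_N$, $Y_t=SV_t$ and $O=S_{N+m}V'x_0\in F$. Given $S=g$, the point $O$ has law $g\nu_m$, where $\nu_m$ is the law of $S_mV'x_0$. By (F1), $\|\nu_m-\nu\|_t\le Ce^{-\gamma m}$ for $t\le\gamma m$.

Since $Y_t=Y_{t+1}v_t$, the sequence $I(O;Y_t)$ is nondecreasing. Its total increase is at most
$$I(O;S)-I(O;Y_0)=I(O;S\mid Y_0)=o(m).$$
For $s\le t\le\gamma m$, put
$$\iota_t=I(O;Y_{t+s})-I(O;Y_{t-s})=I(O;Y_{t+s}\mid Y_{t-s}).$$
Then $\sum_t\iota_t\le2s\cdot o(m)$.

Fix such a $t$, and let $\Lambda_y$ be the law of $O$ given $Y_{t-s}=y$. By Pinsker's inequality, the expected total variation distance between $\Lambda_{Y_{t-s}}$ and the law of $O$ given $Y_{t+s}$ is at most $\sqrt{2\iota_t}$. The latter law is a mixture of measures $g\nu_m$ with $d(g,S)\le4e^{-t-s}$. Hence the function $\Psi(g,y)=\|g^{-1}\Lambda_y-\nu\|_t$, which is at most $2$, satisfies
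$$\mathbb E\,\Psi(S,SV_{t-s})\le\sqrt{2\iota_t}+Ce^{-s}+Ce^{-\gamma m}.\tag{5.2}$$

Let $\pi$ have mass $\varepsilon_1$ and be admissible for $\beta_{t,b}(\mu^{*N})$. Take $(g,g')\in\operatorname{supp}\pi$ and put $u=g^{-1}g'$. For every $y$,
$$\Delta(t)\le\|u\nu-\nu\|_t\le\|u(\nu-g'^{-1}\Lambda_y)\|_t+\|g^{-1}\Lambda_y-\nu\|_t\le C\Psi(g',y)+\Psi(g,y).$$
By (3.1), the laws of $gV_{t-s}$ and $g'V_{t-s}$ differ by at most $Ce^{-s}$ in total variation. Integrating over $y$ gives
$$\Delta(t)\le\mathbb E\,\Psi(g,gV_{t-s})+C\,\mathbb E\,\Psi(g',g'V_{t-s})+Ce^{-s}.$$
Now integrate against $\pi$. Both its marginals are at most $\mu^{*N}$, so (5.2) yields
$$\Delta(t)\le C\big(\sqrt{\iota_t}+e^{-s}+e^{-\gamma m}\big).$$
Average over $t$, use the Cauchy–Schwarz inequality, and let $m\to\infty$. We obtain $\limsup_T\frac1T\sum_{t\le T}\Delta(t)\le Ce^{-s}$. Since $s$ is arbitrary, the proposition follows. ∎

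**Proposition 5.2.** *We have $\dim\nu=D$.*

*Proof.* Fix an integer $s\ge1$. Let $t\to\infty$ along any sequence on which $\Delta(t)\to0$. We claim that eventually
$$H(\nu,\mathcal D_t\mid\mathcal D_{t-s})\ge Ds-C,\tag{5.3}$$
with $C$ independent of $s$. Choose $u=u(t)$ with $e^{-t-b}\le|u|\le e^{-t+b}$ and $\|u\nu-\nu\|_t\to0$.

*Conjugating the displacement.* Let $f$ be Lipschitz on $F$, and let $\varphi$ be a test function for $\|\cdot\|_t$. Then
$$\int\varphi\,d\big(u(f\nu)-f\nu\big)=\int\varphi(ux)\big(f(x)-f(ux)\big)\,d\nu(x)+\int\varphi f\,d(u\nu-\nu).$$
Hence $\|u(f\nu)-f\nu\|_t\to0$. By approximation, this holds for every $f\in L^1(\nu)$.

If $g$ lies in the semigroup generated by $\operatorname{supp}\mu$, then $g\nu\ll\nu$ by stationarity. Therefore
$$\|g^{-1}ug\,\nu-\nu\|_t\le\mathrm{Lip}(g^{-1})\,\|ug\nu-g\nu\|_t\to0.\tag{5.4}$$

By Zariski density, we can fix elements $\gamma_1,\dots,\gamma_r$ of this semigroup whose inverses span the same subspace of $\mathrm{End}(\mathfrak g)$ as $G$. Since $\mathfrak g$ is simple, the vectors $\gamma_l^{-1}X$ span $\mathfrak g$ for every $X\ne0$.

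Put $X=e^t\log u$, so that $e^{-b}\le\|X\|\le2e^b$. Let $X_l(x)\in T_xF$ be the value at $x$ of the vector field defined by $\gamma_l^{-1}X$. These vectors span $T_xF$. By compactness, they are uniformly bounded, and at each $x$ some $D$ of them have determinant of absolute value at least $c$.

*Iterating the displacements.* Put $u_l=\gamma_l^{-1}u\gamma_l$ and
$$y=u_1^{n_1}\cdots u_r^{n_r},$$
where the $n_l$ are independent and uniform on $\{0,\dots,\lfloor e^s\rfloor\}$. Let $x$ have law $\nu$ and be independent of $y$, and put $z=yx$. Since $s$ is fixed, (5.4) gives $\|\mathrm{law}(z)-\nu\|_t\to0$.

In normal coordinates at $x$, uniformly in $x$,
$$z=e^{-t}\Big(\sum_ln_lX_l(x)+O_s(e^{-t})\Big).$$
Given $x$, the point $z$ lies within $Ce^{s-t}$ of $x$. It also lies in any specified cell of $\mathcal D_t$ with probability at most $Ce^{-Ds}$. To see this, fix all the $n_l$ except for $D$ indices with determinant at least $c$; only $O(1)$ choices of the remaining ones reach that cell. Hence
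$$H\big(\mathcal D_t(z)\mid\mathcal D_{t-s}(z)\big)\ge H(\mathcal D_t(z)\mid x)-H(\mathcal D_{t-s}(z)\mid x)\ge Ds-C.$$

By (5.1), we can couple $z$ with a point $z'$ of law $\nu$ so that $d(z,z')\le e^{-t}$ with probability $1-o(1)$. On this event, the cells of $z$ and $z'$ determine each other up to $O(1)$ choices, at both levels $t$ and $t-s$. Off this event, the conditional entropy is at most $Cs$. Conditioning on whether the event occurs gives
$$H\big(\mathcal D_t(z)\mid\mathcal D_{t-s}(z)\big)\le H(\nu,\mathcal D_t\mid\mathcal D_{t-s})+C+o(1).$$
This proves (5.3).

*Summing over scales.* By Proposition 5.1, $\Delta(t)\to0$ along a set of integers of density one. So (5.3) holds on a set of density one. For every $t\ge s$,
$$H(\nu,\mathcal D_t)-H(\nu,\mathcal D_{t-s})\ge H(\nu,\mathcal D_t\mid\mathcal D_{t-s})-C\ge-C.$$
Average over $s\le t\le T$ and let $T\to\infty$. By (F4), we get $s\dim\nu\ge Ds-C$. Now let $s\to\infty$. ∎

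## 6. Proofs of the main results

**Proof of Theorem A.** Lemmas 3.1 and 3.3 give $h_F\le\min\{h,\chi\}$. Suppose that $h_F<h$. Theorem 4.1 and Proposition 5.2 give $\dim\nu=D$, and Lemma 3.3 then gives $h_F=\chi$. Thus $h_F=\min\{h,\chi\}$.

The criterion for full dimension follows from Lemma 3.3. By (F1), $(F,\nu)$ is a $\mu$-boundary. When $H(\mu)<\infty$, a $\mu$-boundary is the Poisson boundary exactly when its Furstenberg entropy equals $h$ [KV]. This gives the last assertion. ∎

**Proof of Theorem B.** Since $\chi=D\ell$, it suffices to show that $h_F=\ell\dim\nu$. For $D=1$ this is Ledrappier's formula (see [HS]). We include the argument for all $D$.

Let $x_N$ be the point at distance $\ell N$ from $o$ on the ray towards $\xi$, and put $W=\mathcal D_{\lfloor\ell N\rfloor}(\xi)$. By the hyperbolic law of cosines, $W$ determines $x_N$ up to bounded distance. Conversely, knowing $x_N$ up to distance $\rho$ leaves at most $Ce^{C\rho}$ possibilities for $W$.

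By (F2), $\mathbb E\,d(S_No,x_N)=o(N)$. Hence $H(W\mid S_NV)=o(N)$, and (3.2) gives $\mathrm{Ent}(S_NV\mid W)\le o(N)$. Therefore
$$H(W)\le I(W;S_NV)+o(N)\le a_N+o(N),$$
$$a_N\le H(W)+\mathrm{Ent}(S_NV\mid W)-\mathrm{Ent}(V)\le H(W)+o(N).$$
Lemma 3.1 and (F4) now give $h_F=\ell\dim\nu$. For $\mathrm{SL}_2(\mathbb R)$ and $\mathrm{SL}_2(\mathbb C)$ we have $\ell=2\lambda_1$. ∎

**Proof of Corollary C.** Under these hypotheses, $h\ge c(\delta)>0$. Hochman and Solomyak [HS, §6] deduce this from work of Breuillard and Gelander, with no Diophantine assumption. Choose $U$ so that $2\log\|g\|_{\mathbb R^2}\le c(\delta)$ for $g\in U$. Then $2\lambda_1\le h$, and Theorem B applies. ∎

**Proof of Corollary D.** The upper bound follows by covering the attractor with cylinders.

For the lower bound, let $\mu_n$ give each $f_w$ with $|w|=n$ a mass proportional to $\|f_w'\|_\infty^s$. The normalising sum is $e^{o(n)}$. The maps $f_i^n$ are hyperbolic and have no common fixed point, so $\mu_n$ is Zariski dense. Its stationary measure is carried by the attractor.

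Put $L_n=-\sum_w\mu_n(f_w)\log\|f_w'\|_\infty$, which grows at least linearly in $n$. Freeness gives $h(\mu_n)=H(\mu_n)=sL_n+o(n)$. Bounded distortion gives $\chi(\mu_n)=L_n+O(1)$. By Theorem B, the dimensions of these stationary measures tend to $\min\{1,s\}$. ∎
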